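\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont,esint,enumerate}
\usepackage[T1]{fontenc}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\theoremstyle{plain}
\newtheorem{theor}{Theorem}
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Tc}{\mathcal T}
\newcommand{\af}{\mathfrak a}
\newcommand{\cvf}{\rightharpoonup}
\newcommand{\D}{\operatorname{D}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\st}{{\operatorname{st}}}
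\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Effective viscosity of Brownian suspensions in motion]{Effective viscosity in motion:\\Hydrodynamic limit for non-dilute Brownian suspensions of permeable spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A settling colloidal suspension is commonly modeled as a Stokes fluid whose viscosity depends on the local particle concentration, which is itself transported by the flow. So far, this model has been derived from particle dynamics only at vanishing volume fraction. We derive it at arbitrary concentration and on arbitrary time intervals for Brownian Debye--Bueche spheres, that is, rigid particles that are permeable to the solvent and may interpenetrate. All many-body hydrodynamic interactions are kept, and we take the continuum limit followed by the limit of small P\'eclet number. The effective viscosity is given by a corrector problem in which the flow is constrained to preserve the statistics of the particles. At small concentration it is strictly larger than the viscosity given by static homogenization.
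\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{General overview}

We study the macroscopic motion of a viscous fluid that carries many small Brownian particles, at a concentration that is not small. In applications such a mixture is described by the transport-Stokes system
\begin{equation}\label{eq:hom}
\left\{\begin{array}{ll}
\partial_t\bar\rho+\bar u\cdot\nabla\bar\rho=0,&\text{in $U$},\\
-\Div\big(2\bar\mu(\bar\rho)\D(\bar u)\big)+\nabla\bar P=f+\bar\rho e,&\text{in $U$},\\
\Div\bar u=0,&\text{in $U$},\\
\bar u=0,&\text{on $\partial U$},\\
\bar\rho|_{t=0}=\rho^\circ,&
\end{array}\right.
\end{equation}
where $\bar\rho$ is the concentration, $e$ accounts for the weight of the particles, and $\bar\mu$ is an effective viscosity. Our main result derives this system from the particle dynamics for a classical model of permeable spheres, and identifies $\bar\mu$ at every concentration.

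\medskip\noindent
We begin with what is known. Einstein~\cite{Einstein} computed the effective viscosity to first order in the volume fraction. Duerinckx and Gloria~\cite{DG} defined it at any volume fraction, through a corrector problem for a stationary ergodic family of separated rigid spheres, and proved the corresponding homogenization theorem. The separation assumption has since been weakened~\cite{D22}, the dilute expansion has been justified~\cite{NS,GVH,DG23}, and the mean settling speed has been analyzed~\cite{DG26}. All these results are static: the positions of the particles are prescribed.

The dynamical results are perturbative. In the mean-field limit, $N$ settling spheres are described by~\eqref{eq:hom} with $\bar\mu=1$, see~\cite{Hofer,Mecherbet}. The closest work to ours is that of H\"ofer and Schubert~\cite{HS}. They captured Einstein's correction to $\bar\mu$ for well-separated non-Brownian spheres whose volume fraction $\phi$ satisfies $\phi\log N\to0$. First-order corrections for non-spherical particles are derived in~\cite{D23}, and Brownian stresses for dilute particles with frozen centers in~\cite{HLM}. In the non-dilute study~\cite{BDG}, the local statistics of the particles are postulated.

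\medskip\noindent
Beyond the dilute regime the viscosity depends on the arrangement of the particles, and the flow distorts this arrangement. In colloids it is thermal motion that restores it, so that a law depending on the concentration alone can be expected when the P\'eclet number is small. However, thermal forces are then large, and a small distortion produces a stress of order one, as explained by Batchelor~\cite{Batchelor}; see~\cite{NB} for Green--Kubo formulas. A derivation of~\eqref{eq:hom} must therefore answer two questions:
\begin{itemize}
\item why the suspension stays in local equilibrium while the particles travel macroscopic distances;
\smallskip\item which corrector problem accounts for the residual Brownian stress.
\end{itemize}

\medskip\noindent
We answer both for the model of Debye and Bueche~\cite{DB} and Brinkman~\cite{Brinkman}, in which a particle is a rigid porous sphere through which the solvent seeps. Particles interact through the solvent only, and they may interpenetrate, as do polymer coils in a theta solvent. These are real simplifications compared with~\cite{DG,HS}, and we do not treat impenetrable no-slip spheres. On the other hand, the long-range many-body interactions are exact, the initial positions are independent, and there is no smallness assumption on the concentration, the forcing, or the time. We know of no published derivation of a closed evolution law for a disordered suspension outside dilute regimes.

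\medskip\noindent
The proof combines Tartar's oscillating test functions, as used in~\cite{DG}, with two-scale convergence~\cite{BMW,ZP} and the entropy method~\cite{GPV}. The system is of non-gradient type in the sense of Varadhan~\cite{Varadhan}, and Proposition~\ref{prop:corr} plays the role of his characterization of closed forms. Non-gradient diffusions with Poisson equilibrium and finite-range mobility are studied in~\cite{GGM,GGMN}, and decompositions by degree are used for lattice gases in~\cite{LY}. Two observations are specific to the present problem. First, the Wiener--It\^o expansion decouples the constraint in our corrector problem, despite the long-range interactions. Second, the friction between overlapping particles prevents them from concentrating, so that the theory of DiPerna and Lions~\cite{DPL} applies in the limit. The macroscopic entropy is then conserved, and this cancels the diverging term in the energy balance.

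\subsection{Main results}

Let $d\ge3$ and let $U\subset\R^d$ be a bounded Lipschitz domain, with $|U|=1$ for simplicity. We fix $T>0$, a friction coefficient $\kappa>0$, a vector $e\in\R^d$, a force $f\in L^\infty(0,T;L^2(\R^d)^d)$, and a concentration $\rho^\circ\in L^\infty(U)$ with $\rho^\circ\ge0$ and $m:=\int_U\rho^\circ>0$. We consider $N$ spheres $I_i:=B_\e(x_i)$ with centers $X=(x_1,\ldots,x_N)\in U^N$ in the container $U_\e:=U+B_\e$, where
\[N\e^d=m,\qquad\e\le1.\]
The total volume of the particles thus does not depend on $\e$. Their empirical concentration is $\pi_X:=\e^d\sum_i\delta_{x_i}$.

Given forces $F_i$ on the particles, the fluid velocity $u$ and the rigid motions $v_i+\Theta_i(x-x_i)$ of the particles, with $\Theta_i$ skew-symmetric, solve
\begin{equation}\label{eq:micro}
\left\{\begin{array}{ll}
-\triangle u+\nabla P+\kappa\e^{-2}\sum_i\mathds1_{I_i}\big(u-v_i-\Theta_i(x-x_i)\big)=f,&\text{in $U_\e$},\\
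\Div u=0,&\text{in $U_\e$},\\
u=0,&\text{on $\partial U_\e$},\\
\kappa\e^{-2}\int_{I_i}(v_i-u)=F_i,&\forall i,\\
\int_{I_i}\Theta(x-x_i)\cdot\big(u-v_i-\Theta_i(x-x_i)\big)=0,&\forall i,\ \forall\,\Theta\text{ skew}.
\end{array}\right.
\end{equation}
We extend $u$ by zero. The associated dissipation is the quadratic form
\begin{equation}\label{eq:diss}
\Dc_X(u,v):=\int_{\R^d}|\nabla u|^2+\kappa\e^{-2}\sum_i\min_{\Theta\text{ skew}}\int_{I_i}|u-v_i-\Theta(x-x_i)|^2.
\end{equation}
We write the thermal energy as $k_BT=\theta\e^d$, so that $1/\theta$ is the P\'eclet number at the scale of a particle. The law $g_t$ of the centers obeys the Smoluchowski equation
\begin{equation}\label{eq:smol}
\partial_tg+\sum_i\Div_{x_i}(gv_i)=0\quad\text{in $U^N$},\qquad g_0=(\rho^\circ/m)^{\otimes N},
\end{equation}
with no-flux boundary conditions. Here $u=u(t,\cdot;X)$ and $v_i=v_i(t,X)$ solve~\eqref{eq:micro} with the gravitational and thermal forces
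\begin{equation}\label{eq:force}
F_i=\e^d\big(e-\theta\nabla_{x_i}\log g_t(X)\big).
\end{equation}
The map $F\mapsto v$ is affine, and for fixed $N$ its linear part (the mobility matrix) is bounded and uniformly positive definite. Hence~\eqref{eq:smol} is a linear uniformly parabolic equation, with a unique weak solution $g\in L^2(0,T;H^1(U^N))$.

\medskip\noindent
We now define the effective viscosity. Let $\Pm_\rho$ be the law of the Poisson process $\eta$ of intensity $\rho$ on $\R^d$, and let $\tau_x\eta$ be the translate of $\eta$ by $-x$. A \emph{microflow} is a pair $Z=(G,s)\in L^2(\Pm_\rho)^{d\times d}\times L^2(\Pm_\rho)^d$ such that $x\mapsto G(\tau_x\eta)$ is almost surely the gradient of a divergence-free field $u(\cdot;\eta)$. The vector $s$ is the slip of a particle added at the origin: a particle $x\in\eta$ has velocity
\[v(x;\eta):=\fint_{B(x)}u(\cdot;\eta)+s\big(\tau_x(\eta-\delta_x)\big).\]
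With $Q$ the orthogonal projection of $L^2(B)^d$ onto the complement of rigid motions, the counterpart of~\eqref{eq:diss} per unit volume is
\[\|Z\|_\rho^2:=\E_\rho|G|^2+\rho\kappa\,\E_\rho\Big[\|Qu(\cdot;\eta+\delta_0)\|_{L^2(B)}^2+|B||s|^2\Big].\]
We call \emph{polynomial} a finite sum of variables $\varphi(\eta)=\sum_{y_1,\ldots,y_n\in\eta}^{\ne}h(y_1,\ldots,y_n)$ with $h\in C_c^\infty$. A microflow is \emph{admissible} if $\|Z\|_\rho<\infty$ and if, for all polynomials $\varphi$,
\begin{equation}\label{eq:adm}
\ell_\varphi(Z):=\E_\rho\sum_{x\in\eta}\Big(v(x;\eta)-\fint_Bu(\cdot;\eta)\Big)\cdot\nabla_x\varphi(\eta)=0,
\end{equation}
where $\nabla_x$ is the gradient with respect to the particle at $x$. This means that the motion, seen from the fluid, leaves the Poisson law invariant to first order. Let $\Kc_\rho$ be the space of admissible microflows. For symmetric trace-free $E\ne0$ we set
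\begin{equation}\label{eq:def-mu}
2\bar\mu(\rho)|E|^2:=|E|^2+\min\big\{\|Z\|_\rho^2\,:\,Z\in\Kc_\rho,\ \E_\rho G=E\big\},
\end{equation}
which does not depend on $E$, cf.~Proposition~\ref{prop:corr}. For $\rho=0$ microflows reduce to constant matrices and $\bar\mu(0)=1$.

\medskip\noindent
A \emph{weak solution} of~\eqref{eq:hom} is a pair $\bar\rho\in L^\infty((0,T)\times U)$, $\bar u\in L^2(0,T;H^1_0(U)^d)$, with $\bar\rho\ge0$ weakly continuous in time, that satisfies the equations in the sense of distributions. The transport equation is understood in $\R^d$ after extension by zero. We denote by $\dist$ the bounded Lipschitz distance between measures.

\begin{theor}\label{th:main}
There is a function $\e_0:(0,\infty)\to(0,1]$, depending on the data, such that the following holds along any sequence of parameters with $\theta\uparrow\infty$ and $\e\le\e_0(\theta)$.
\begin{enumerate}[(i)]
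\item Up to a subsequence, there is a probability space carrying random configurations $X^\e_t$ of law $g_t$, $t\in[0,T]$, and a random weak solution $(\bar\rho,\bar u)$ of~\eqref{eq:hom}, with $\bar\mu$ given by~\eqref{eq:def-mu}, such that
\begin{gather*}
\sup_{t\le T}\dist(\pi_{X_t^\e},\bar\rho_t)\to0\quad\text{almost surely},\qquad
\E\int_0^T\|u(t,\cdot;X^\e_t)-\bar u_t\|_{L^2(\R^d)}^2\,dt\to0,\\
\E\int_0^T\Dc_{X^\e_t}(u,v)\,dt\to\E\int_0^T\!\!\int_U2\bar\mu(\bar\rho)|\D(\bar u)|^2.
\end{gather*}
\item If~\eqref{eq:hom} has a weak solution $(\rho^*,u^*)$ with $\nabla\rho^*,\nabla u^*\in L^\infty((0,T)\times U)$, then it is the only one, and along the whole sequence
\[\sup_{t\le T}\int_{U^N}\dist(\pi_X,\rho^*_t)\,g_t(X)\,dX+\int_0^T\!\!\int_{U^N}\|u(t,\cdot;X)-u^*_t\|_{L^2(\R^d)}^2\,g_t(X)\,dX\,dt\to0.\]
\item If $\rho^\circ$ is constant, the condition $\e\le\e_0(\theta)$ can be replaced by $\theta\e^d\to0$. The whole sequence then converges as in~(ii), to $\bar\rho\equiv m$ and the Stokes flow of viscosity $\bar\mu(m)$.
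\end{enumerate}
\end{theor}

Our second result describes $\bar\mu$. Let $\mu_\st(\rho)$ be defined as in~\eqref{eq:def-mu} but without the constraint~\eqref{eq:adm}. The optimal slip is then zero, and $\mu_\st$ is the analogue for permeable spheres of the static viscosity of~\cite{DG}. Define the one-particle coefficient $\mu_1$ by
\begin{equation}\label{eq:mu1}
2\mu_1|E|^2:=\min_{\Div\psi=0}J_1(\psi),\qquad J_1(\psi):=\int_{\R^d}|\nabla\psi|^2+\kappa\|Q(Ex+\psi)\|_{L^2(B)}^2.
\end{equation}

\begin{theor}\label{th:mu}
The function $\bar\mu$ is nondecreasing and locally Lipschitz on $[0,\infty)$, and
\[1+\mu_1\rho\le\bar\mu(\rho)\le1+\mu_1\rho+C\rho^2\qquad\text{for all $\rho\ge0$}.\]
As $\kappa\uparrow\infty$, the coefficient $\mu_1$ increases to Einstein's value $\frac{d+2}2|B|$. Moreover,
\[\bar\mu(\rho)\ge\mu_\st(\rho)+\tfrac1C\rho^2\qquad\text{for $\rho\le\tfrac1C$}.\]
\end{theor}

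Thus the suspension is locally Poisson in the limit, and yet its viscosity is not that of a frozen Poisson suspension.

\begin{rem}[Order of limits]
The condition $\e\le\e_0(\theta)$ expresses that the continuum limit is taken at fixed P\'eclet number, which is then sent to zero. In particular the diffusivity, of order $\theta\e^2$, does not appear in~\eqref{eq:hom}. The function $\e_0$ is obtained by compactness and is not explicit.
\end{rem}

\begin{rem}[Nature of the limit]
Uniqueness of weak solutions of~\eqref{eq:hom} is not known in general, which is why~(i) involves a subsequence and a possibly random limit. The configurations $X_t^\e$ are a coupling of the laws $g_t$, given by the flow of the velocities $v_i$. They are not the Brownian trajectories themselves, with which they share all one-time laws.
\end{rem}

\subsection*{Notation}
\begin{itemize}
\item We write $A^s$ for the symmetric part of a matrix, $\D(u)=(\nabla u)^s$, $B_r(x)$ for balls, $B_r=B_r(0)$, $B(x)=B_1(x)$, and $B=B_1(0)$.
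\smallskip\item Constants $C$, and those implicit in $\lesssim$ and $O(\cdot)$, may depend on the data and on fixed test functions, but never on $\e$ or $\theta$.
\smallskip\item $\Bc$ is the class of bounded measurable functions of $\eta$ that depend only on its restriction to some ball. For $\varphi\in\Bc$, the mean $\hat\varphi(\rho):=\E_\rho\varphi$ is smooth and Lipschitz in $\rho\ge0$.
\smallskip\item The configuration $X$ seen from a point $x$, and from the particle $i$, is
\[\eta^x_X:=\sum_j\delta_{(x_j-x)/\e},\qquad\eta^i_X:=\sum_{j\ne i}\delta_{(x_j-x_i)/\e}.\]
\item For a pair $(u,v)$ we set $u^i(y):=\e^{-1}u(x_i+\e y)$ and $s_i:=\e^{-1}(v_i-\fint_{I_i}u)$, so that
\begin{equation}\label{eq:diss2}
\Dc_X(u,v)=\int_{\R^d}|\nabla u|^2+\e^d\sum_iq_i,\qquad q_i:=\kappa\|Qu^i\|_{L^2(B)}^2+\kappa|B||s_i|^2.
\end{equation}
\end{itemize}

\section{Construction of correctors}\label{sec:corr}

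In this section we solve~\eqref{eq:def-mu} and show that its Euler--Lagrange equation need only be tested with a few bounded local microflows. This is essential, as only such fields can be used as test functions out of equilibrium.

Let $\Hc_\rho$ be the space of microflows with finite norm. For a trace-free matrix $A$, we write $(A,0)$ for the microflow with $u=Ax$ and no slip. The \emph{elementary microflows} $Z'=(G',s')$ are of two types.
\begin{enumerate}[(I)]
\item Given $\varphi\in\Bc$ and a divergence-free $\xi\in C^\infty_c(\R^d)^d$, set
\[u'(x;\eta):=\int\xi(x-z)\varphi(\tau_z\eta)\,dz,\qquad s'(\eta):=\fint_B\big(u'(\cdot;\eta)-u'(\cdot;\eta+\delta_0)\big).\]
Each particle is thus advected by the flow that would exist in its absence.
\smallskip\item Let $k\in\{1,2\}$, let $\Xi\in C_c^\infty((B_R)^k)^{dk}$ be divergence-free in $\R^{dk}$, and let $\varphi\in\Bc$ vanish when $\eta(B_R)$ exceeds some constant. Set $u'=0$, give each ordered $k$-tuple $(y_l)_l$ of distinct particles the velocity
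\[\int\Xi(y_1-z,\ldots,y_k-z)\,\varphi\Big(\tau_z\Big(\eta-\sum_l\delta_{y_l}\Big)\Big)\,dz,\]
and add up the contributions. That is, $s'(\eta)=\int\Xi(-z)\varphi(\tau_z\eta)dz$ for $k=1$, and
\[\qquad s'(\eta)=\sum_{y\in\eta}\int\big(\Xi_1(-z,y-z)+\Xi_2(y-z,-z)\big)\varphi(\tau_z(\eta-\delta_y))\,dz\qquad\text{for $k=2$}.\]
\end{enumerate}
In both cases $G'$ and $s'$ have components in $\Bc$. We restrict $\xi$ and $\Xi$ to countable sets that are $C^1$-dense among divergence-free test fields supported in each $B_R$ or $(B_R)^k$, $R\in\mathbb N$. We restrict $\varphi$ to indicator functions of the algebra generated by the events $\{\eta(O)=j\}$, with $O$ a rational box. The family of elementary microflows is then countable and independent of~$\rho$.

\begin{prop}\label{prop:corr}
Let $\rho\ge0$, and set $\af_\rho(A,A'):=A:A'+2(\bar\mu(\rho)-1)A^s:(A')^s$.
\begin{enumerate}[(i)]
\item $\Kc_\rho$ is a closed subspace of the Hilbert space $\Hc_\rho$. For each trace-free $A$, there is a unique $Z_A$ of minimal norm in $\{Z\in\Kc_\rho:\E_\rho G=A\}$, and $\langle Z_A,Z_{A'}\rangle_\rho=\af_\rho(A,A')$.
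\item If $Z\in\Kc_\rho$ has mean gradient $\E_\rho G=A$ and is orthogonal to all elementary microflows, then
\[\langle Z,(A',0)\rangle_\rho=\af_\rho(A,A')\qquad\text{for all trace-free $A'$}.\]
\end{enumerate}
\end{prop}

We use two standard facts on Poisson processes, cf.~\cite[Chapters~4, 12, 18]{LP}. The first is Mecke's formula $\E_\rho\sum_{x\in\eta}F(x,\eta)=\rho\int\E_\rho F(x,\eta+\delta_x)dx$. The second is the Wiener--It\^o isometry. Define the \emph{kernels} of a random variable $F$ by
\[F_n(Y):=\sum_{Y'\subset Y}(-1)^{n-|Y'|}\,\E_\rho F\Big(\eta+\sum_{y\in Y'}\delta_y\Big),\qquad Y=(y_1,\ldots,y_n)\in(\R^d)^n.\]
Then, for $F,F'\in L^2(\Pm_\rho)$,
\begin{equation}\label{eq:fock}
\E_\rho[FF']=\sum_{n\ge0}\frac{\rho^n}{n!}\int F_nF_n',
\end{equation}
and every sequence of symmetric kernels with finite norm comes from a unique $F\in L^2(\Pm_\rho)$. Polynomials are the variables with finitely many nonzero kernels, all in $C_c^\infty$, and they are dense in $L^p(\Pm_\rho)$ for $p<\infty$. By Mecke's formula and density, \eqref{eq:fock} also holds if $F\in L^p(\Pm_\rho)$, $p>1$, and $F'$ is a polynomial. The kernels of $F(\tau_x\cdot)$ are $F_n(Y-x)$, and those of $F(\cdot+\delta_y)$ are $F_n+F_{n+1}(y,\cdot)$ for almost all $y$.

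\begin{proof}[Proof of Proposition~\ref{prop:corr}]
The case $\rho=0$ is trivial, so let $\rho>0$. We proceed in five steps.

\step1 The dissipation in terms of kernels.\\
A matrix field $G\in L^2(\Pm_\rho)$ defines a microflow if and only if all the fields $x\mapsto G_n(Y-x)$ are curl-free and trace-free. For $n\ge1$, a change of variables gives
\[\int_{(\R^d)^{n-1}}\int_{\R^d}|G_n((0,Y')-x)|^2\,dx\,dY'=\|G_n\|_{L^2}^2.\]
As $d\ge3$, we may thus write $G_n(Y-x)=\nabla u_n(x;Y)$ for a unique divergence-free $u_n(\cdot;Y)\in L^{2d/(d-2)}(\R^d)^d$. It satisfies $u_n(x+z;Y+z)=u_n(x;Y)$. We also set $u_0(x):=Ax$, where $A=G_0=\E_\rho G$. By the Poincar\'e and Sobolev inequalities,
\begin{equation}\label{eq:kernel-bd}
\int\|Qu_n(\cdot;Y)\|_{L^2(B)}^2dY\lesssim\|G_n\|_{L^2}^2,\qquad\int\|u_{n+1}(\cdot;0,Y)\|_{L^2(B)}^2dY\lesssim\|G_{n+1}\|_{L^2}^2.
\end{equation}
For $1<p<2$, Mecke's formula gives
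\[\E_\rho\int_{B_R}|\nabla u(\cdot;\eta+\delta_0)|^p=\rho^{-1}\E_\rho\big[|G|^p\eta(B_R)\big]\lesssim_{R,\rho}\big(\E_\rho|G|^2\big)^{p/2}.\]
So $Qu(\cdot;\eta+\delta_0)$ is well defined, and it depends continuously on $G$ with values in $L^p(\Pm_\rho\times B)$. This shows that $\Hc_\rho$ is complete. The kernels of this variable are $Q(u_n(\cdot;Y)+u_{n+1}(\cdot;0,Y))$, and~\eqref{eq:fock} yields
\begin{multline}\label{eq:series}
\|Z\|_\rho^2=\sum_{n\ge0}\frac{\rho^n}{n!}\int_{(\R^d)^n}\Big(|G_n(Y)|^2+\rho\kappa\big\|Q\big(u_n(\cdot;Y)+u_{n+1}(\cdot;0,Y)\big)\big\|_{L^2(B)}^2\\
+\rho\kappa|B||s_n(Y)|^2\Big)dY.
\end{multline}
By~\eqref{eq:kernel-bd}, every microflow with finitely many nonzero kernels belongs to $\Hc_\rho$.

\step2 The constraint in terms of kernels.\\
To a symmetric kernel $b\in L^2((\R^d)^n)^d$ we associate the vector field $b^\sharp$ on $(\R^d)^{n+1}$ whose $k$th block is $b((x_l-x_k)_{l\ne k})$. Set
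\[b_n(Y):=s_n(Y)+\fint_Bu_{n+1}(\cdot;0,Y),\]
which is square-integrable by~\eqref{eq:kernel-bd}. We claim that
\begin{equation}\label{eq:adm2}
\text{\eqref{eq:adm} holds}\quad\Longleftrightarrow\quad\Div b_n^\sharp=0\ \text{ for all $n\ge1$}.
\end{equation}
Let $\varphi$ be a polynomial whose only kernel is $\varphi_{n+1}=h$. The only kernel of $\nabla_x[\varphi(\eta+\delta_x)]$ is then $\nabla_xh(x,\cdot)$. The $n$th kernel of $v(x;\eta+\delta_x)-\fint_Bu(\cdot;\eta+\delta_x)$ is
\[b_n(Y-x)+\Big(\fint_{B(x)}u_n(\cdot;Y)-\fint_Bu_n(\cdot;Y)\Big)-\fint_Bu_{n+1}(\cdot;x,Y).\]
By Mecke's formula and~\eqref{eq:fock}, $\ell_\varphi(Z)$ is $\rho^{n+1}/n!$ times the integral of this expression against $\nabla_xh(x,Y)$. The term in parentheses is divergence-free in $x$ and does not contribute. By symmetry, the last term contributes a multiple of
\[\int\Big(\fint_Bu_{n+1}(\cdot;Y')\Big)\cdot\sum_k\nabla_kh(Y')\,dY'=\Div_z\Big|_{z=0}\int\Big(\fint_{B(z)}u_{n+1}(\cdot;Y')\Big)h(Y')\,dY'=0.\]
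Hence $\ell_\varphi(Z)=\frac{\rho^{n+1}}{(n+1)!}\int b_n^\sharp\cdot\nabla h$. Since $\Div b_n^\sharp$ is symmetric and $b_0^\sharp$ is constant, \eqref{eq:adm2} follows. Note that this condition does not involve $\rho$ and does not couple different $b_n$'s.

\step3 Proof of~(i), and truncation.\\
By~\eqref{eq:kernel-bd} and~\eqref{eq:adm2}, the space $\Kc_\rho$ is closed and contains each $(A,0)$. So $Z_A$ exists, is unique, and is linear in $A$. Adding a constant skew matrix to $G$ only changes the term $|G_0|^2$ in~\eqref{eq:series}. Hence $\|Z_A\|_\rho^2-|A|^2$ is a quadratic form of $A^s$. It is invariant under the orthogonal group, so it is a multiple of $|A^s|^2$. This proves~(i).

The inversion $u(x;\eta)\mapsto-u(-x;-\eta)$, $s(\eta)\mapsto-s(-\eta)$ preserves $\Kc_\rho$, the norm, and the mean gradient, and it changes the sign of $b_0$. By uniqueness, $b_0=0$ for $Z_A$.

For $Z\in\Kc_\rho$, let $Z^{(k)}$ be obtained by keeping the kernels $G_n$ for $n\le k$ and $s_n$ for $n\le k-1$. This keeps $b_n$ for $n\le k-1$ and sets the others to zero, so $Z^{(k)}\in\Kc_\rho$. By~\eqref{eq:kernel-bd}, $\|Z-Z^{(k)}\|_\rho^2$ is at most $C(1+\rho)$ times the sum of the terms $n\ge k$ in~\eqref{eq:series}. Therefore
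\begin{equation}\label{eq:trunc}
Z^{(k)}\to Z\quad\text{in $\Hc_\rho$}.
\end{equation}

\step4 Microflows of type~(I).\\
For $n\ge1$, let $\mathcal V_n$ be the space of microflows whose only kernels are $G_n$ and $s_{n-1}$, with $b_{n-1}=0$. We show that $\mathcal V_n$ lies in the closed span of the microflows of type~(I).

For fixed $\xi$, Mecke's formula bounds $\|Z'\|_\rho^2$ by $C_\rho\E_\rho[\varphi^2(1+\eta(B_R))]$ for some $R$. So $\varphi\mapsto Z'$ is continuous from $L^4(\Pm_\rho)$ to $\Hc_\rho$, and the closed span contains the microflows obtained from polynomials $\varphi$. If the only kernel of $\varphi$ is $\varphi_n=h$, then $Z'\in\mathcal V_n$ and $u'_n(x;Y)=\int\xi(x-z)h(Y-z)dz$. For any element of $\mathcal V_n$ we find
\[\int G_n:G_n'=\int h(Y)\Big(\int\nabla u_n(x;Y):\nabla\xi(x)\,dx\Big)dY.\]
If this vanishes for all $h$ and $\xi$, then $u_n=0$, because divergence-free test fields are dense among divergence-free fields of $\dot H^1(\R^d)^d$. The kernels $G_n'$ therefore span a dense subspace for the $L^2$ norm. By~\eqref{eq:kernel-bd}, this norm controls $\|\cdot\|_\rho$ on $\mathcal V_n$, and the claim follows.

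\step5 Microflows of type~(II), and proof of~(ii).\\
Let $Z=(G,s)$ be as in~(ii). By stationarity and Mecke's formula, orthogonality to the microflows of type~(II) means that $\E_\rho[\varphi F]=0$ for all allowed $\varphi$, where
\begin{align*}
F&=\int s(\tau_x\eta)\cdot\Xi(x)\,dx&&\text{if $k=1$},\\
F&=\iint\big(s(\tau_x(\eta+\delta_{x'})),\,s(\tau_{x'}(\eta+\delta_x))\big)\cdot\Xi(x,x')\,dx\,dx'&&\text{if $k=2$}.
\end{align*}
Hence $F=0$ almost surely, and its kernels vanish. The case $k=1$ shows that $s_n(Y-x)$ is curl-free in $x$. The case $k=2$ then shows that $(s_{n+1}(x'-x,Y-x),s_{n+1}(x-x',Y-x'))$ is curl-free in $(x,x')$. Thus every $s_n^\sharp$ is curl-free on $(\R^d)^{n+1}$.

Let $n\ge1$ and let $b$ be a kernel of order $n$ with $\Div b^\sharp=0$. Both $s_n^\sharp$ and $b^\sharp$ are invariant under diagonal translations and square-integrable on the subspace $\Pi=\{\sum_kx_k=0\}$. At a frequency $\zeta\in\Pi\setminus\{0\}$, their Fourier transforms are respectively parallel and orthogonal to $\zeta$. Since $\int_\Pi s_n^\sharp\cdot b^\sharp$ is a positive multiple of $\int s_n\cdot b$, we get $\int s_n\cdot b=0$. So $Z$ is orthogonal to the microflow with no fluid velocity whose only slip kernel is $b$.

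As $b_0=0$ for $Z_{A'}$, each truncation of $Z_{A'}-(A',0)$ is a finite sum of such microflows and of elements of the spaces $\mathcal V_n$. By Step~4 and~\eqref{eq:trunc}, we obtain $\langle Z,(A',0)\rangle_\rho=\langle Z,Z_{A'}\rangle_\rho$. Finally, $Z-Z_A$ is admissible with zero mean gradient, hence orthogonal to $Z_{A'}$ by minimality. This proves~(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:mu}]
Fix a symmetric trace-free $E$ with $|E|=1$. By~\eqref{eq:adm2} and~\eqref{eq:trunc}, $2\bar\mu(\rho)-1$ is the infimum of~\eqref{eq:series} over a set of finite kernel sequences that does not depend on $\rho$. We use this in three steps.

\step1 Regularity and first-order bounds.\\
The coefficients in~\eqref{eq:series} are nonnegative, so $\bar\mu$ is nondecreasing. Let $0<\rho<\rho'$ and $t=\rho/\rho'$. Replacing $(u_n,s_n)$ by $(t^nu_n,t^{n+1}s_n)$ multiplies $b_n$ by $t^{n+1}$ and preserves~\eqref{eq:adm2}. We have $(\rho')^nt^{2n}\le\rho^n$, $\rho't^2\le\rho$, and by convexity
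\[\rho'\|Q(u_n+tu_{n+1})\|^2\le\rho\|Q(u_n+u_{n+1})\|^2+(\rho'-\rho)\|Qu_n\|^2.\]
With~\eqref{eq:kernel-bd}, this gives $2\bar\mu(\rho')-1\le(1+C(\rho'-\rho))(2\bar\mu(\rho)-1)$.

The coefficient of $\rho$ in~\eqref{eq:series} is $J_1(u_1(\cdot;0))+\kappa|B||s_0|^2$, whence $\bar\mu(\rho)\ge1+\mu_1\rho$. Let $\psi_E$ be the decaying minimizer of $J_1$, and write $\psi^y:=\psi_E(\cdot-y)$. The choice $u_1(\cdot;y)=\psi^y$, with $s=0$ and $u_n=0$ for $n\ge2$, is admissible and gives the upper bound. Local Lipschitz continuity follows.

As $\kappa\uparrow\infty$, $\min J_1$ increases to the minimum of $\int|\nabla\psi|^2$ under the constraint $\D(\psi+Ex)=0$ in $B$. This is Einstein's one-sphere problem, whose value is $(d+2)|B|$.

\step2 Reduction of the strict inequality to two particles.\\
For a two-point kernel $w$, set
\[J_2(w):=\int_{\R^d}\Big(\tfrac12\|\nabla w(\cdot;0,y)\|_{L^2(\R^d)}^2+\kappa\|Q(\psi^y+w(\cdot;0,y))\|_{L^2(B)}^2\Big)dy,\]
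and let $\chi$ be its minimizer. Choosing $u_1=\psi^y$ and $u_2=\chi$ gives
\[2\mu_\st(\rho)-1\le1+2\mu_1\rho+J_2(\chi)\rho^2+C\rho^3.\]
For an admissible sequence, set $\delta:=\|\nabla(u_1(\cdot;0)-\psi_E)\|_{L^2}$. The coefficient of $\rho$ in~\eqref{eq:series} is at least $2\mu_1+\delta^2$. For small $\rho$, by Young's inequality and~\eqref{eq:kernel-bd}, that of $\rho^2$ is at least $(1-C\rho)c_2-\delta^2/\rho$, where
\[c_2:=\inf\big\{J_2(u_2)+\kappa|B|\|s_1\|_{L^2}^2\,:\,\Div b_1^\sharp=0\big\}.\]
Hence $2\bar\mu(\rho)-1\ge1+2\mu_1\rho+c_2\rho^2-C\rho^3$. By uniform convexity, $c_2>J_2(\chi)$ unless $(u_2,s_1)=(\chi,0)$ satisfies the constraint. The field $\gamma(y):=\fint_B\chi(\cdot;0,y)$ is odd, so it remains to show that $\Div\gamma\not\equiv0$.

\step3 The two-particle motion is compressible.\\
We use the method of reflections, as in the computation of Batchelor and Green~\cite{BG} for hard spheres. Let $Q_y$ be the analogue of $Q$ on $B(y)$. Let $\Tc_yh$ be the decaying divergence-free minimizer of $\int|\nabla w|^2+\kappa\|Q_y(h+w)\|^2$. It is the Stokes flow generated by the force $-\kappa\mathds1_{B(y)}Q_y(h+\Tc_yh)$, which has zero mean and zero torque. Therefore
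\[|\nabla^j\Tc_yh(x)|\lesssim_j|x-y|^{1-d-j}\|\nabla h\|_{L^2(B(y))}\qquad\text{for $|x-y|\ge2$}.\]
For $\psi_E=\Tc_0(Ex)$, the trace-free dipole moment of the force is a multiple of $E$ by isotropy. It is nonzero, since $\kappa\int_BQ(Ex+\psi_E)\cdot Ex=2\mu_1$. Thus, for some $c\ne0$ independent of $E$,
\begin{equation}\label{eq:far}
\psi_E(x)=-c\,(x\cdot Ex)\,x\,|x|^{-d-2}+O(|x|^{-d}),
\end{equation}
and this expansion can be differentiated.

By symmetry of the kernel, $\chi(\cdot;0,y)$ minimizes
\[\int|\nabla w|^2+\kappa\|Q_0(\psi^y+w)\|^2+\kappa\|Q_y(\psi^0+w)\|^2\]
for each $y$. It equals $w'+w''$, with $w'=\Tc_0(\psi^y+w'')$ and $w''=\Tc_y(\psi^0+w')$. Comparison with $w=0$ shows that both generating forces are $O(|y|^{-d})$ in $L^2$ for large $y$. Hence $\nabla w''$ on $B$ and $\nabla w'$ on $B(y)$ are $O(|y|^{-2d})$. Linearizing $\psi^0$ on $B(y)$, we deduce with $S:=\D(\psi_E)(y)$ that
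\[\gamma(y)=\fint_B\Tc_0\psi^y+\psi_S(-y)+O(|y|^{-2d}).\]
The first term is a convolution of $\psi_E$ with a compactly supported matrix kernel that is equivariant under the orthogonal group. The Fourier symbol of this kernel has the form $\alpha\operatorname{Id}+\beta\,\zeta\otimes\zeta$, so the first term is divergence-free in $y$. By~\eqref{eq:far},
\[\psi_S(-y)=c^2(d-1)(y\cdot Ey)\,y\,|y|^{-2d-2}+O(|y|^{-2d}).\]
The leading term is homogeneous of degree $1-2d$ and has divergence $-c^2d(d-1)(y\cdot Ey)|y|^{-2d-2}\not\equiv0$. Rescaling $y$, we conclude that $\Div\gamma\not\equiv0$.
\end{proof}

\section{Propagation of local equilibrium}\label{sec:loc}

We start with the energy balance. The weak form of~\eqref{eq:micro} and~\eqref{eq:force} reads
\begin{equation}\label{eq:weak}
\Dc_X\big((u,v),(u',v')\big)=\int f\cdot u'+\e^d\sum_i(e-\theta\nabla_{x_i}\log g)\cdot v_i',
\end{equation}
for all divergence-free $u'\in H^1_0(U_\e)^d$ and all $v'\in\R^{dN}$, with $\nabla\log g:=0$ where $g=0$. Testing~\eqref{eq:smol} with $\log(g+\delta)$ and letting $\delta\downarrow0$, we find that $\int_0^T\int g|\nabla\log g|^2$ is finite and that $\frac d{dt}\int g\log g=\int gv\cdot\nabla\log g$. In particular $\int_0^T\int g|v|^2<\infty$. By the superposition principle~\cite[Theorem~8.2.1]{AGS}, there is a random absolutely continuous path $X^\e_t$, of law $g_t$ for each $t$, such that $\dot X^\e_t=v(t,X^\e_t)$. From now on all quantities are evaluated along this path, and we write $u_\e$, $\pi_t$, $\Dc_t$, $\eta_t^x$, $\eta_t^i$.

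Define the entropies
\[\Sc_t:=\e^d\int_{U^N}g_t\log g_t\ge0,\qquad\Sc(\rho):=\int_U\rho\log(\rho/m),\]
so that $\Sc_0=\Sc(\rho^\circ)$. Choosing $(u',v')=(u,v)$ in~\eqref{eq:weak} gives
\begin{equation}\label{eq:energy}
\theta(\Sc_t-\Sc_0)+\E\int_0^t\Dc_{t'}\,dt'=\E\int_0^t\!\!\int f\cdot u_\e+\E\int(e\cdot x)\,d(\pi_t-\pi_0).
\end{equation}
By Poincar\'e's inequality,
\begin{equation}\label{eq:apriori}
\theta(\Sc_t-\Sc_0)+\tfrac12\E\int_0^t\Dc_{t'}\,dt'\le C.
\end{equation}
This does not bound the dissipation uniformly in $\theta$, because the entropy might decrease. The next result rules this out in the continuum limit.

\begin{prop}\label{prop:loc}
Consider a sequence of parameters $(\e,\theta)$ with $\e\to0$, along which $\sup_t\Sc_t+\E\int_0^T\Dc_t\,dt$ is bounded. Up to a subsequence, the paths can be realized on a common standard probability space $\Omega$ so that the following holds.
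\begin{enumerate}[(i)]
\item \emph{Transport:} $u_\e\cvf\bar u$ in $L^2(\Omega\times(0,T);H^1(\R^d)^d)$, where $\bar u_t\in H^1_0(U)^d$ is divergence-free. Almost surely $\sup_t\dist(\pi_t,\bar\rho_t)\to0$, where $\bar\rho$ is the bounded solution of $\partial_t\bar\rho+\bar u\cdot\nabla\bar\rho=0$ with datum $\rho^\circ$.
\item \emph{No loss of entropy:} $\liminf\Sc_t\ge\Sc_0$ for all $t$.
\item \emph{Local equilibrium:} if also $\limsup\Sc_t\le\Sc_0$, then for all $a\in C_c^\infty(U)$ and $\varphi\in\Bc$,
\[\int_Ua(x)\varphi(\eta_t^x)\,dx\to\int_Ua\,\hat\varphi(\bar\rho_t),\qquad\e^d\sum_ia(x_i)\varphi(\eta^i_t)\to\int_Ua\,\bar\rho_t\,\hat\varphi(\bar\rho_t),\qquad\text{in $L^1(\Omega)$}.\]
\end{enumerate}
\end{prop}

We use the following results of~\cite{DPL}, for a divergence-free velocity in $L^2(0,T;H^1)$ with compact support. Bounded weak solutions of the transport equation exist and are unique. They are renormalized: smooth functions of a solution are solutions, and the distribution function is conserved. The commutator between the transport operator and a spatial mollification, applied to a bounded function, tends to $0$ in $L^1$.

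\begin{proof}
We repeatedly use the entropy inequality
\begin{equation}\label{eq:entr}
\E\Psi(X_t^\e)\le\Sc_t+\e^d\log\int_{U^N}\exp(\e^{-d}\Psi).
\end{equation}
The argument has four steps.

\step1 Crowded particles are rare.\\
Call a particle $K$-\emph{crowded} if at least $K$ others lie within distance $2\e$. Let $c_K(X)$ be $\e^d$ times the number of such particles. We claim that
\begin{equation}\label{eq:crowd}
\sup_{\e,t}\E\,c_K(X_t^\e)\to0\qquad\text{as $K\uparrow\infty$}.
\end{equation}
Partition $\R^d$ into cubes $O$ of side $\e$, containing $n_O$ centers each. Assigning each crowded particle to the most populated of the $5^d$ surrounding cubes, we get $c_K\le5^d\e^d\sum_On_O\mathds1_{n_O\ge5^{-d}K}$. The uniform law on $U^N$ is that of a Poisson process of intensity $N\mathds1_U$ conditioned on an event of probability $\gtrsim N^{-1/2}$. For this process the $n_O$ are independent with mean at most $m$, and at most $C\e^{-d}$ cubes meet $U$. So~\eqref{eq:entr} gives, for all $\lambda>0$,
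\[\lambda\E c_K\le C+C\log\E\exp\big(5^d\lambda n\mathds1_{n\ge5^{-d}K}\big),\]
where $n$ is Poisson with mean $m$. Let $K\uparrow\infty$ and then $\lambda\uparrow\infty$.

\step2 A truncated concentration.\\
The entropy bound does not allow us to pass to the limit in the flux $\e^d\sum_iv_i\delta_{x_i}$, so we discard crowded particles. Fix a smooth nondecreasing $\beta$ with $\beta=0$ on $(-\infty,\frac12]$ and $\beta=1$ on $[1,\infty)$. Let $j(i,k)$ be the $k$th nearest neighbor of particle $i$, and $r_{i,k}$ its distance to $x_i$ (infinite if $k\ge N$). Set
\[w_i:=\frac1K\sum_{k=K+1}^{2K}\beta(r_{i,k}/\e),\qquad\pi^K:=\e^d\sum_iw_i\delta_{x_i},\qquad\rho_\e^K:=\frac1{|B|}\sum_iw_i\mathds1_{I_i}.\]
If $w_i>0$, fewer than $2K$ other particles lie within distance $\e/2$ of $x_i$, whence $\rho_\e^K\le CK$. If $w_i<1$, then $i$ is $K$-crowded. The key estimate is
\begin{equation}\label{eq:key}
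\e^d\sum_i|\dot w_i|\lesssim\Dc_t^{1/2}\,c_K^{1/2},
\end{equation}
with a constant independent of $K$.

Suppose that $|x_i-x_j|\le\e$, and let $z$ be the midpoint. Then $B_{\e/2}(z)\subset I_i\cap I_j$. By~\eqref{eq:diss} and~\eqref{eq:diss2}, on this ball the rigid motions of the two particles differ from $u_\e$ by at most $C\e q_i^{1/2}$ and $C\e q_j^{1/2}$ in quadratic mean. As they are affine, their values at $z$ differ by at most $C\e(q_i^{1/2}+q_j^{1/2})$. The rotational parts at $z$ are orthogonal to $x_i-x_j$, so
\[\Big|\frac d{dt}|x_i-x_j|\Big|\lesssim\e\big(q_i^{1/2}+q_j^{1/2}\big).\]
Almost surely, for almost all $t$, the mutual distances are distinct. Hence
\[\sum_i|\dot w_i|\lesssim\frac1K\sum_i\sum_{k=K+1}^{2K}\mathds1_{r_{i,k}\le\e}\big(q_i^{1/2}+q_{j(i,k)}^{1/2}\big).\]
In each nonzero term, both $i$ and $j(i,k)$ are $K$-crowded. By Stone's lemma~\cite{Stone}, a point is among the $2K$ nearest neighbors of at most $C_dK$ others. (Cover the directions by cones of aperture less than $\pi/3$; in each cone only the $2K$ closest points can qualify.) The right-hand side is thus at most $C$ times the sum of $q_j^{1/2}$ over $K$-crowded $j$, and~\eqref{eq:key} follows from the Cauchy--Schwarz inequality.

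Let $Y_\e^K:=\int_0^T\e^d\sum_i|\dot w_i|\,dt$. By~\eqref{eq:crowd} and~\eqref{eq:key}, $Y^K_\e$ is bounded in $L^2(\Omega)$, and there are $\delta_K\to0$, independent of $\e$, such that
\begin{equation}\label{eq:deltaK}
\E Y_\e^K+\E\sup_t(\pi_t-\pi_t^K)(\R^d)\le\delta_K.
\end{equation}

\step3 Proof of~(i).\\
Since $v_i=\fint_{I_i}u_\e+\e s_i$, we have for every test function $a$,
\begin{equation}\label{eq:piK}
\frac d{dt}\int a\,d\pi_t^K=\int\rho_\e^K\,u_\e\cdot\nabla a+\e^d\sum_i\dot w_i\,a(x_i)+O_K(\e\Dc_t^{1/2}).
\end{equation}
The exact derivative is at most $C_K\|a\|_{C^1}\Dc_t^{1/2}$. Each $\pi^K$ is therefore tight in the space of continuous paths of measures on $\overline U$ of mass at most $m$. By Skorokhod's theorem, along a subsequence and on a common probability space, which we enlarge to carry the paths $X^\e$, all the $\pi^K$ converge almost surely, uniformly in time, to limits $\rho^K\le CK$. Then $\rho_\e^K\to\rho^K$ strongly in $L^2(\Omega\times(0,T);H^{-1}(\R^d))$.

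Extracting further, we get $u_\e\cvf\bar u$ as stated, and $Y_\e^K\cvf Y^K$ in $L^2(\Omega)$. The field $\bar u_t$ vanishes outside $\overline U$, so it belongs to $H^1_0(U)^d$. We integrate~\eqref{eq:piK} against test functions of time and pass to the weak limit in $L^2(\Omega)$, for a countable dense set of test functions. Almost surely, $\partial_t\rho^K+\Div(\bar u\rho^K)$ is then a measure of total variation at most $Y^K$. By the law of large numbers $\rho_0^K\le\rho^\circ$, and so $\E\|\rho^\circ-\rho^K_0\|_{L^1}\le\delta_K$.

Let $\bar\rho$ be the bounded solution with velocity $\bar u$ and datum $\rho^\circ$. Mollify in space the equation for the bounded function $\rho^K-\bar\rho$ and estimate its $L^1$ norm. The transport term drops out by incompressibility, and the commutator vanishes in the limit. This yields
\[\sup_t\|\rho_t^K-\bar\rho_t\|_{L^1}\le\|\rho_0^K-\rho^\circ\|_{L^1}+Y^K,\]
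where the right-hand side has expectation at most $2\delta_K$. With~\eqref{eq:deltaK}, we conclude that $\sup_t\dist(\pi_t,\bar\rho_t)\to0$ in probability, hence almost surely along a subsequence. By renormalization,
\begin{equation}\label{eq:renorm}
0\le\bar\rho\le\|\rho^\circ\|_{L^\infty},\qquad\Sc(\bar\rho_t)=\Sc_0\quad\text{for all $t$}.
\end{equation}

\step4 Proof of~(ii) and~(iii).\\
Fix $t$, $a$, and $\varphi$. Set $\Gamma(X):=\int a(x)\varphi(\eta_X^x)dx$ and $\hat\Gamma(\sigma):=\int a\hat\varphi(\sigma)$. Let $(\sigma_j)_j$ be uniformly dense among positive continuous functions on $\overline U$ with integral $m$.

Under $(\sigma_j/m)^{\otimes N}$, the configuration $\eta_X^x$ converges locally in total variation to $\Pm_{\sigma_j(x)}$ for $x\in U$, so the mean of $\Gamma$ tends to $\hat\Gamma(\sigma_j)$. Moving one particle changes $\Gamma$ by at most $C\e^d$. The bounded differences inequality~\cite{McD} thus gives, for $\lambda\ge0$,
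\[\int_{U^N}\exp\big(\lambda\e^{-d}|\Gamma-\hat\Gamma(\sigma_j)|\big)\,(\sigma_j/m)^{\otimes N}\le2\exp\big((C\lambda^2+o(1))\e^{-d}\big),\]
with $C$ independent of $j$. Apply~\eqref{eq:entr} to
\[\Psi:=\max_{j\le J}\Big(\int\log(\sigma_j/m)\,d\pi_X+\lambda|\Gamma-\hat\Gamma(\sigma_j)|\Big).\]
Bounding the exponential of the maximum by a sum, we obtain $\E\Psi\le\Sc_t+C\lambda^2+o(1)$. By~(i) and the triangle inequality, this implies
\[\E\max_{j\le J}\Big(\int\bar\rho_t\log(\sigma_j/m)-\lambda|\hat\Gamma(\sigma_j)-\hat\Gamma(\bar\rho_t)|\Big)+\lambda\E|\Gamma-\hat\Gamma(\bar\rho_t)|\le\Sc_t+C\lambda^2+o(1).\]
For $0<\delta<1$, the function $(1-\delta)\bar\rho_t+\delta m$ is an almost everywhere limit of $\sigma_j$'s that are uniformly bounded above and below. So, as $J\uparrow\infty$, the maximum increases to $\Sc(\bar\rho_t)=\Sc_0$, cf.~\eqref{eq:renorm}. The choice $\lambda=0$ proves~(ii). Under the assumption of~(iii), we get $\limsup\E|\Gamma-\hat\Gamma(\bar\rho_t)|\le C\lambda$ for all $\lambda>0$, which is the first convergence.

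For the second one, apply the first to
\[\varphi_K(\eta):=\mathds1_{\eta(B)\le K}\,\frac1{|B|}\sum_{y\in\eta\cap B}\varphi(\tau_y(\eta-\delta_y)).\]
The quantity $\int a\varphi_K(\eta_t^x)dx$ differs from $\e^d\sum_ia(x_i)\varphi(\eta_t^i)$ by $O(\e+c_K)$. By Mecke's formula, $\hat\varphi_K(\rho)\to\rho\hat\varphi(\rho)$ locally uniformly. We conclude by~\eqref{eq:crowd}.
\end{proof}

\section{Proof of the homogenization result}

We now prove Theorem~\ref{th:main}, in eight steps.

\step1 Choice of $\e_0$ and compactness.\\
For fixed $\theta$, the assumption of Proposition~\ref{prop:loc} holds by~\eqref{eq:apriori}. Item~(ii), applied to arbitrary subsequences, gives $\liminf_{\e\to0}\Sc_T\ge\Sc_0$. We may thus choose $\e_0(\theta)$ so that
\[\theta(\Sc_0-\Sc_T)\le1/\theta\quad\text{and}\quad\theta\e^d\le1/\theta\qquad\text{for all $\e\le\e_0(\theta)$}.\]
In the rest of the proof we only use that
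\begin{equation}\label{eq:regime}
\theta\to\infty,\qquad\theta\e^d\to0,\qquad\limsup\theta(\Sc_0-\Sc_T)\le0.
\end{equation}
If $\rho^\circ$ is constant, then $\Sc_0=0\le\Sc_T$ and the last condition is automatic.

By~\eqref{eq:apriori} and~\eqref{eq:regime}, $\E\int_0^T\Dc_t\,dt$ is bounded and $\Sc_t\le\Sc_0+C/\theta$. All the conclusions of Proposition~\ref{prop:loc} therefore hold along a subsequence. In particular, for $\varphi\in\Bc$,
\begin{equation}\label{eq:H-1}
\mathds1_U(x)\,\varphi(\eta_t^x)\to\mathds1_U\,\hat\varphi(\bar\rho)\quad\text{strongly in $L^2(\Omega\times(0,T);H^{-1}(\R^d))$}.
\end{equation}
Passing to the limit in~\eqref{eq:energy} and using the transport equation, we also get
\begin{equation}\label{eq:limsup}
\limsup\E\int_0^T\Dc_t\,dt\le\E\int_0^T\!\!\int_U(f+\bar\rho e)\cdot\bar u.
\end{equation}

\step2 Two-scale limits.\\
Consider the measure $\nu:=\Pm(d\w)\,dt\,dx\,\Pm_{\bar\rho_t(x)}(d\eta)$, with $x\in U$. We use as test functions $\Phi$ the finite sums of products $\alpha(\w,t)a(x)\varphi(\eta)$, with $\alpha$ bounded measurable, $a\in C_c^\infty(U)$, and $\varphi\in\Bc$. They form an algebra, which is dense in the separable spaces $L^2(\nu)$ and $L^2(\bar\rho\nu)$. By Proposition~\ref{prop:loc}(iii),
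\[\E\int_0^T\!\!\int_U|\Phi(\w,t,x,\eta^x_t)|^2\to\int|\Phi|^2d\nu,\qquad\E\int_0^T\e^d\sum_i|\Phi(\w,t,x_i,\eta^i_t)|^2\to\int|\Phi|^2\bar\rho\,d\nu.\]
By~\eqref{eq:diss2}, a diagonal extraction, and Riesz' theorem, there are $G\in L^2(\nu)^{d\times d}$, $s\in L^2(\bar\rho\nu)^d$, and $W\in L^2(\bar\rho\nu;L^2(B)^d)$ such that, for all $\Phi$,
\begin{gather*}
\E\int_0^T\!\!\int_U\nabla u_\e\,\Phi(\w,t,x,\eta_t^x)\to\int G\Phi\,d\nu,\\
\E\int_0^T\e^d\sum_i(s_i,Qu_\e^i)\,\Phi(\w,t,x_i,\eta_t^i)\cvf\int(s,W)\Phi\,\bar\rho\,d\nu.
\end{gather*}
Each of the three contributions to the dissipation is lower semicontinuous for this convergence.

Let $\Psi(z,\eta)$ be bounded and measurable, vanish for $|z|>R$, and depend only on $\eta|_{B_R}$. The change of variables $x\mapsto x+\e z$, the test function $\int\Psi(z,\tau_{-z}\eta)dz\in\Bc$, and the stationarity of $\Pm_\rho$ yield
\begin{equation}\label{eq:shift}
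\E\int_0^T\!\!\int_U\alpha a\int\nabla u_\e(x+\e z):\Psi(z,\eta_t^x)\,dz\to\int\alpha a\int G(\tau_z\eta):\Psi(z,\eta)\,dz\,d\nu.
\end{equation}
Below, identities that hold for almost all $(\w,t,x)$ are first obtained for a countable dense family of test objects, as in Section~\ref{sec:corr}, and then extended by continuity.

\step3 The limit is a microflow.\\
We show that, for almost all $(\w,t,x)$, the pair $Z:=(G,s)(\w,t,x,\cdot)$ belongs to $\Hc_{\bar\rho}$, has mean gradient $\nabla\bar u(\w,t,x)$, and satisfies $W=Qu(\cdot;\eta+\delta_0)$.

The choice $\varphi=1$ gives the mean, and $G$ is clearly trace-free. For $\Psi=\varphi(\eta)\Psi_0(z)$ with $\Psi_0$ a divergence-free matrix test field, the left-hand side of~\eqref{eq:shift} vanishes. Hence $G(\tau_z\eta)$ is a gradient in $z$.

Next, let $h\in C^\infty(\overline B)^d$. As $Qh$ has zero mean, solving a Neumann problem gives a bounded $\Psi_h$, extended by zero outside $B$, such that $\int_BQw\cdot h=\int_B\nabla w:\Psi_h$ for all $w$. Let $\varphi\in\Bc$ vanish when $\eta(B_2)$ exceeds some constant. Then
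\[\e^d\sum_ia(x_i)\varphi(\eta^i_t)\int_BQu_\e^i\cdot h=\int a(x)\,\nabla u_\e(x):\tilde\varphi(\eta_t^x)\,dx+O(\e\Dc_t^{1/2}),\]
where $\tilde\varphi(\eta):=\sum_{y\in\eta}\Psi_h(-y)\varphi(\tau_y(\eta-\delta_y))$ is bounded and local. Passing to the limit and using Mecke's formula, we obtain
\[\bar\rho\,\E_{\bar\rho}\Big[\varphi\int_BW\cdot h\Big]=\E_{\bar\rho}[G:\tilde\varphi]=\bar\rho\,\E_{\bar\rho}\Big[\varphi\int_BQu(\cdot;\eta+\delta_0)\cdot h\Big].\]
This identifies $W$ where $\bar\rho>0$; elsewhere $W$ and $s$ play no role. In particular,
\begin{equation}\label{eq:liminf}
\liminf\E\int_0^T\Dc_t\,dt\ge\E\int_0^T\!\!\int_U\|Z\|_{\bar\rho}^2.
\end{equation}

\step4 The limit is admissible.\\
Let $\varphi^\circ$ be a polynomial with kernels supported in $B_R$. Let $R_K(\eta)$ be the distance from the origin to the $K$th closest point of $\eta$, and set $\varphi:=\varphi^\circ\,\beta(R_K-R)$, with $\beta$ as in Section~\ref{sec:loc}. Then $\varphi\in\Bc$, it is Lipschitz in the positions, and $\sum_{y\in\eta}|\nabla_y\varphi|\le C_K$ away from the negligible set where two points are at the same distance from the origin.

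Let $\langle u_\e\rangle(x):=\fint_{B_\e(x)}u_\e$, which is divergence-free, and let $y_i:=(x_i-x)/\e$. Along the path, the chain rule gives
\begin{equation}\label{eq:chain}
\big(\partial_t+\langle u_\e\rangle\cdot\nabla_x\big)\varphi(\eta_t^x)=\sum_i\Big(s_i+\frac{\langle u_\e\rangle(x_i)-\langle u_\e\rangle(x)}\e\Big)\cdot\nabla_{y_i}\varphi(\eta_t^x).
\end{equation}
We test this with $\alpha(\w,t)a(x)$, where $\alpha$ is smooth and compactly supported in time. By~\eqref{eq:H-1} and the weak convergence of $\langle u_\e\rangle$ in $L^2(\Omega\times(0,T);H^1)$, the left-hand side converges to $\partial_t\hat\varphi(\bar\rho)+\Div(\bar u\hat\varphi(\bar\rho))$. This vanishes, since $\bar\rho$ is renormalized.

On the right-hand side, the velocity differences are of the form treated in~\eqref{eq:shift}, with the bounded function
\[\Psi(z,\eta)=\sum_{y\in\eta}\nabla_y\varphi\otimes y\int_0^1\frac{\mathds1_B(z-\sigma y)}{|B|}\,d\sigma.\]
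After integration against $a$, the slip term equals
\[\e^d\sum_ia(x_i)\,s_i\cdot\int(\nabla_y\varphi)(\tau_{-y}\eta_t^i+\delta_y)\,dy+O(\e\Dc_t^{1/2}),\]
where the integral is a bounded local function of $\eta_t^i$. By Step~2 and Mecke's formula, the right-hand side of~\eqref{eq:chain} thus converges to $\ell_\varphi(Z)$. Hence $\ell_\varphi(Z)=0$ almost everywhere.

Finally, $\varphi$ and $\varphi^\circ$ have the same gradients when $\eta(\overline B_{R+1})<K$, and these gradients are bounded by a power of $1+\eta(B_R)$ uniformly in $K$. Letting $K\uparrow\infty$ gives $\ell_{\varphi^\circ}(Z)=0$. So $Z\in\Kc_{\bar\rho}$ almost everywhere.

\step5 Oscillating test functions.\\
The thermal force in~\eqref{eq:weak} has the diverging prefactor $\theta$. We eliminate it by using particle velocities $v'(X)$ that are exactly divergence-free in $\R^{dN}$. We consider three families.
\begin{enumerate}[$\bullet$]
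\item For a divergence-free $\bar v\in C_c^\infty(U)^d$, let $u':=\bar v$ and $v_i':=\fint_{I_i}\bar v$.
\smallskip\item For an elementary microflow $Z'$ of type~(I) and $a\in C_c^\infty(U)$, let
\[u'(x;X):=\e^{1-d}\int\xi\big(\tfrac{x-z}\e\big)a(z)\varphi(\eta_X^z)\,dz,\qquad v_i':=\fint_{I_i}u'(\cdot;X\setminus\{x_i\}).\]
\item For $Z'$ of type~(II) and $a\in C_c^\infty(U)$, let $u':=0$. Give each ordered $k$-tuple of distinct particles $(x_{i_1},\ldots,x_{i_k})$ the velocity
\[\e^{1-d}\int\Xi\big(\tfrac{x_{i_1}-z}\e,\ldots,\tfrac{x_{i_k}-z}\e\big)\,a(z)\,\varphi\big(\eta^z_{X\setminus\{x_{i_1},\ldots,x_{i_k}\}}\big)\,dz,\]
and let $v'$ be the sum of these contributions.
\end{enumerate}
For small $\e$, the field $u'$ is divergence-free and supported in $U$. The field $v'$ is a finite sum of bounded fields. Each of them moves one or two particles, and is smooth, divergence-free, and compactly supported in the corresponding variables. Thus $\int_{U^N}v'\cdot\nabla h=0$ for all $h\in H^1(U^N)$.

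The limit $\bar\rho$ may be random, so we also multiply~\eqref{eq:weak} by an observable
\[\Lambda(t,\pi_X):=\Lambda_0\Big(t,\int h_1\,d\pi_X,\ldots,\int h_l\,d\pi_X\Big),\]
with $\Lambda_0,h_1,\ldots,h_l$ smooth and compactly supported. Since $\sum_i|\nabla_{x_i}\Lambda|\lesssim1$ and $\max_i|v_i'|\lesssim1$, the thermal contribution is
\[-\theta\e^d\int_{U^N}\Lambda\,v'\cdot\nabla g=\theta\e^d\int_{U^N}g\,v'\cdot\nabla\Lambda=O(\theta\e^d)\to0.\]
For the first family, the slips $s_i'$ vanish and $Q(u')^i=Q(\nabla\bar v(x_i)y)+O(\e)$. For the other two, $u'$ and $v_i'$ are $O(\e)$, and uniformly in $X$,
\begin{gather*}
\nabla u'(x)=a(x)G'(\eta^x_X)+O(\e),\qquad s_i'=a(x_i)s'(\eta^i_X)+O(\e),\\
Q(u')^i=a(x_i)\,Qu'(\cdot;\eta^i_X+\delta_0)+O(\e),
\end{gather*}
where the right-hand sides involve the fields of the microflow $Z'$. The last of these local functions takes values in a compact subset of $L^2(B)^d$, so it is a uniform limit of finite-dimensional ones. We may therefore pass to the limit by Steps~2--3, and we obtain
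\begin{align}
\E\int_0^T\Lambda(t,\bar\rho_t)\int_U\Big(\langle Z,(\nabla\bar v,0)\rangle_{\bar\rho}-(f+\bar\rho e)\cdot\bar v\Big)&=0,\label{eq:test0}\\
\E\int_0^T\Lambda(t,\bar\rho_t)\int_Ua\,\langle Z,Z'\rangle_{\bar\rho}&=0.\label{eq:test1}
\end{align}

\step6 The effective equation in conditional mean.\\
Let $\Gc$ be the $\sigma$-algebra on $\Omega\times(0,T)$ generated by $(t,\bar\rho_t)$. Let $\tilde u$ and $\tilde Z$ be the averages of $\bar u$ and $Z$ with respect to the regular conditional law given $\Gc$. Given $\Gc$ and $x$, the density $\bar\rho_t(x)$ is fixed. So $\tilde Z$ is a Bochner integral in the fixed Hilbert space $\Kc_{\bar\rho_t(x)}$, and its mean gradient is $\nabla\tilde u$.

The observables $\Lambda$ form an algebra that generates $\Gc$. By~\eqref{eq:test1}, $\tilde Z$ is thus almost everywhere orthogonal to all elementary microflows. Proposition~\ref{prop:corr}(ii) and~\eqref{eq:test0} now give, for almost all $(\w,t)$,
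\begin{equation}\label{eq:tilde}
\int_U\af_{\bar\rho}(\nabla\tilde u,\nabla\bar v)=\int_U(f+\bar\rho e)\cdot\bar v\qquad\text{for all divergence-free $\bar v\in H^1_0(U)^d$}.
\end{equation}
For such fields $\int\nabla\tilde u:\nabla\bar v=2\int\D(\tilde u):\D(\bar v)$, so the left-hand side equals $\int_U2\bar\mu(\bar\rho)\D(\tilde u):\D(\bar v)$.

\step7 Conclusion: proof of~(i).\\
We compare upper and lower bounds for the dissipation, in the spirit of~\cite{SS}. Write $\mathcal E(w):=\E\int_0^T\int_U\af_{\bar\rho}(\nabla w,\nabla w)$. Since $f+\bar\rho e$ is $\Gc$-measurable, \eqref{eq:limsup} and~\eqref{eq:tilde} yield
\[\limsup\E\int_0^T\Dc_t\,dt\le\E\int_0^T\!\!\int_U(f+\bar\rho e)\cdot\tilde u=\mathcal E(\tilde u).\]
On the other hand, by~\eqref{eq:liminf}, Step~4, and Proposition~\ref{prop:corr}(i),
\[\liminf\E\int_0^T\Dc_t\,dt\ge\E\int_0^T\!\!\int_U\|Z\|_{\bar\rho}^2\ge\mathcal E(\bar u)=\mathcal E(\tilde u)+\mathcal E(\bar u-\tilde u).\]
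Hence $\bar u=\tilde u$, the pair $(\bar\rho,\bar u)$ is almost surely a weak solution of~\eqref{eq:hom}, and the dissipation converges as stated.

It remains to prove the strong convergence of $u_\e$. As equality holds in~\eqref{eq:liminf}, each of the three contributions to the dissipation converges. In particular $\E\int_0^T\int|\nabla u_\e|^2\to\int|G|^2d\nu$. Given $\delta>0$, choose a matrix-valued test function $\Phi$ with $\|G-\Phi\|_{L^2(\nu)}\le\delta$. Expanding the square, we find
\[\limsup\E\int_0^T\!\!\int_{\R^d}|\nabla u_\e-\Phi(\w,t,x,\eta_t^x)|^2\le\delta^2.\]
By~\eqref{eq:H-1}, the oscillating field converges in $L^2(\Omega\times(0,T);H^{-1})$ to $\E_{\bar\rho}\Phi$, which is within $\delta$ of $\nabla\bar u$ in $L^2$. Thus $\nabla u_\e\to\nabla\bar u$ in $L^2(\Omega\times(0,T);H^{-1})$. All these fields are supported in a fixed ball, and so $u_\e\to\bar u$ in $L^2(\Omega\times(0,T)\times\R^d)$.

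\step8 Uniqueness: proof of~(ii) and~(iii).\\
Let $(\rho^*,u^*)$ be as in~(ii), and let $(\bar\rho,\bar u)$ be any weak solution. By Theorem~\ref{th:mu}, $\bar\mu\ge1$ is Lipschitz on $[0,\|\rho^\circ\|_{L^\infty}]$. Subtracting the Stokes equations, we get for almost all $t$,
\[\|\bar u-u^*\|_{H^1(U)}\lesssim\big(1+\|\nabla u^*\|_{L^\infty}\big)\|\bar\rho-\rho^*\|_{L^2(U)}.\]
The bounded function $h:=\bar\rho-\rho^*$ solves $\partial_th+\bar u\cdot\nabla h=-\mathds1_U(\bar u-u^*)\cdot\nabla\rho^*$. By renormalization, $\frac d{dt}\|h\|_{L^2}^2\lesssim\|h\|_{L^2}^2$, and so $h=0$ and $\bar u=u^*$. All subsequences have the same deterministic limit, which proves~(ii).

If $\rho^\circ$ is constant, then $\bar\rho\equiv m$ by~\eqref{eq:renorm}, and $\bar u$ is the unique Stokes flow of viscosity $\bar\mu(m)$. Together with Step~1, this proves~(iii).\qed

\end{document}
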